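\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\near}{\mathrm{near}}
\newcommand{\gray}{\mathrm{gray}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\Large Min-Max Hierarchical Correlation Clustering via Look-Ahead}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\small
We give the first constant-factor approximation for min-max hierarchical correlation clustering. The input is a sequence of weighted layers, each a complete graph with edges labeled $(+)$ or $(-)$. The task is to find nested clusterings, one per layer, so that the largest total disagreement at a vertex is as small as possible. Constant factors were known for the min-max objective on a single layer, and for the sum objective on many layers. Our ratio does not depend on the number of layers or on their weights.

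The result comes from a per-vertex rounding theorem. Any solution of the standard linear program can be turned into one hierarchy in which \emph{every} vertex pays at most $216$ times its own fractional cost. With another constant, the same holds when a vertex measures its errors in $\ell_p$, for any fixed $p\ge1$. Consequently, we approximate every monotone norm of the vertex costs within a constant factor, both for hierarchical correlation clustering and for fitting ultrametrics. For fitting general tree metrics we handle every monotone symmetric norm.

The rounding is deterministic and combinatorial. Its main idea is to let a vertex act as a pivot only if its neighborhood is well separated, on average, over every stretch of layers that starts at the current one.
\end{abstract}

\section{Introduction}

Correlation clustering~\cite{BBC04} asks for a partition of a complete graph whose edges carry the labels $+$ and $-$. An edge is a \emph{disagreement} if it is positive and cut, or negative and not cut. The classical objective counts all disagreements, so it allows a few vertices to be clustered very badly. Puleo and Milenkovic~\cite{PM18} therefore proposed \emph{local} objectives, which take a norm of the vector of disagreements at the vertices. The main example is the min-max objective. Their $48$-approximation was improved to $7$ by Charikar, Gupta and Schwartz~\cite{CGS17} and to $5$ by Kalhan, Makarychev and Zhou~\cite{KMZ19}. These three results bound the cost of each vertex by its own cost in a linear program (LP). For min-max, combinatorial methods later gave the ratio $4$~\cite{HIA24} and then, in the work of Cao, Roche and Su~\cite{CRS25}, the ratio $3$, with $3+\epsilon$ in nearly linear time.

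A second line of work replaces the partition by a hierarchy. In \emph{hierarchical correlation clustering} we have a set $V$ of $n$ vertices and $\ell$ layers. Layer $i$ has a weight $\delta_i>0$ and a set $E_i^+$ of positive pairs, and all other pairs are negative in that layer. A \emph{hierarchy} is a sequence of partitions $\mathcal C_1,\dots,\mathcal C_\ell$ in which each refines the next. The error $\err(u,v)$ of a pair is the total weight of the layers $i$ in which $uv$ is a disagreement of $\mathcal C_i$. This problem contains \emph{ultrametric fitting}, where we are given distances $D$, seek an ultrametric $U$, and set $\err(u,v)=|U(u,v)-D(u,v)|$. In \emph{tree fitting}, $U$ may be any tree metric. Both fitting problems go back to Cavalli-Sforza and Edwards~\cite{CE67}.

For the sum of all errors, Ailon and Charikar~\cite{AC11} gave an $O(\log n\log\log n)$-approximation. Cohen-Addad, Das, Kipouridis, Parotsidis and Thorup~\cite{CDKPT24} obtained the first constant, and An, Kao, Lee and Lee~\cite{AKLL25} reduced it to $25.79$ for hierarchies. These are guarantees on the total. They give no control over where a particular vertex ends up in the tree, and we know of no nontrivial local guarantee when the number of layers is unbounded. So we ask:

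\begin{quote}
Is there a hierarchy, computable in polynomial time, in which the worst-off vertex pays only a constant times what is necessary?
\end{quote}

We show that there is, in a general form. For $p\ge 1$, define the cost of a vertex $u$ by
\[
\rho_p(u)=\Big(\sum_{v\ne u}\err(u,v)^p\Big)^{1/p},
\]
and for a monotone norm $F$ on $\mathbb R^V$ consider the objective $F\big((\rho_p(u))_{u\in V}\big)$. The \emph{min-max} objective is the case $p=1$, $F=\ell_\infty$. For $\ell=1$ this is the problem of~\cite{CRS25}. We assume that $F$ comes with an oracle for values and subgradients.

\begin{theorem}\label{thm:main}
Fix $p\ge1$. Each of the following problems has a deterministic polynomial-time approximation algorithm for the objective $F\big((\rho_p(u))_u\big)$, with a ratio $2^{O(p)}$ that depends on $p$ alone.
\begin{enumerate}
\item (Hierarchies) Hierarchical correlation clustering, for every monotone norm $F$. For the min-max objective the ratio is $216$.
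\item (Ultrametrics) Ultrametric fitting, for every monotone norm $F$. For the min-max objective the ratio is $216$.
\item (Trees) Tree fitting, for every monotone symmetric norm $F$.
\end{enumerate}
\end{theorem}

A constant is the best that one can expect, because the case $p=1$, $F=\ell_1$ is APX-hard~\cite{CDKPT24}. All three items rest on the following statement about the LP of Ailon and Charikar, which we recall in Section~\ref{sec:prelim}.

\begin{theorem}[Per-vertex rounding]\label{thm:round}
Fix $p\ge1$. Given a feasible LP solution in which the pair $uv$ has cost $e(u,v)$, one can compute in deterministic polynomial time a hierarchy with
\[
\rho_p(u)\le C_p\Big(\sum_{v\ne u}e(u,v)^p\Big)^{1/p}\qquad\text{for every }u\in V,
\]
where $C_1\le216$ and $C_p=2^{O(p)}$.
\end{theorem}

Taking $F=\ell_p$ gives the $\ell_p$-norm of all pairwise errors, up to the factor $2^{1/p}$. For $1<p<\infty$ the best published ratio for this objective is $O((\log n\log\log n)^{1/p})$~\cite{AC11}, and improving it for $p=2$ is left open in~\cite{CDKPT24}. Thus one special case of Theorem~\ref{thm:main} reads as follows.

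\begin{corollary}
For every fixed $p\ge1$, ultrametrics and tree metrics can be fitted in the $\ell_p$-norm within a constant factor.
\end{corollary}

We do not improve the ratio for a single layer. Our algorithms also solve a convex program, so they do not match the nearly linear running time of~\cite{CRS25}.

\subsection{Additional Related Works}

On one layer, the sum objective has a $1.387$-approximation~\cite{GS26}, and there are clusterings that approximate all $\ell_q$-norms of the disagreement vector at once~\cite{DMN24,CLY25}. The largest error of a single \emph{pair} is a different and easier objective than ours. It can be minimized exactly for ultrametrics~\cite{FKW95} and within a factor $3$ for trees~\cite{ABFPT99}. The number of pairs with nonzero error can be approximated within a constant~\cite{CFLM22,CG24}. Streaming algorithms for tree fitting appear in~\cite{CDKP25}.

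We use several known ideas. Building a hierarchy bottom-up, while most of each cluster stays in a core of small diameter, is due to~\cite{CDKPT24} and is also used in~\cite{AKLL25}. Treating vertices whose cluster is forced separately from vertices that can afford to be alone is the starting point of~\cite{HIA24,CRS25} and of sparse-dense decompositions~\cite{CLMNPT21,AW22}. Our look-ahead condition is modeled on the one-sided Hardy--Littlewood maximal function. The passage from trees to ultrametrics through a root is from~\cite{ABFPT99}. We change how the distances to the root are estimated.

\subsection{Technical Overview}

\paragraph{One Layer.} Join two vertices when their LP distance is at most $1/14$. Call a pair \emph{near} if it is joined, \emph{gray} if its distance in this graph is between $2$ and $13$, and \emph{far} otherwise. The LP pays a constant for every gray pair, so a vertex may make a constant number of mistakes per gray partner. A vertex with many gray partners can be left alone. A vertex with few has an almost isolated neighborhood, and we make that neighborhood a cluster.

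\paragraph{The Difficulty with Many Layers.} Think of the layers as time, with the weights as durations. Edges appear as time passes, and merges cannot be undone. Consider groups $B_1,B_2,\dots$ of rapidly growing sizes, where $B_j$ becomes adjacent to $B_{j-1}$ at a time that increases with $j$. Each new group looks isolated when it arrives, so it absorbs the cluster of its predecessors. Eventually $B_1$ sits in a huge cluster of far vertices, and the LP pays nothing for these pairs. The sum objective hardly notices, since $B_1$ is small. A local objective does. Refusing the merges is no remedy, as it deprives a group of its larger neighbor. The right choice depends on sizes and durations that lie in the future.

\paragraph{Look-Ahead.} We call a vertex \emph{clean} at time $t$ if, on every interval that starts at $t$, its gray time is at most $1/8$ of its near time. Only clean vertices may act as pivots. A vertex can afford to be alone whenever it is not clean, since those times are covered by intervals with much gray time.

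Each cluster remembers its latest pivot as its \emph{leader}, and a new pivot absorbs the clusters whose leaders are close to it. The leaders of a vertex $u$ can still drift away from $u$. Our main structural result, Lemma~\ref{lem:drift}, shows that $u$ can always pay for this. If the leaders drift, then some earlier leader $b$ lies at a moderate distance from $u$. Because $b$ was clean, whatever goes wrong for $u$ afterwards is small compared with the near time of $b$. And the neighbors of $b$ are gray for $u$. So the damage is charged to the LP cost of $u$ itself, possibly in much earlier layers.

\section{Preliminaries}\label{sec:prelim}

We fix $p\ge 1$ and write $\norm{\cdot}$ for the $\ell_p$-norm. For a function $f$ on pairs, $f_u$ is the vector $(f(u,v))_{v\ne u}$. We write $x_+=\max(x,0)$.

\paragraph{Time.} Choose reals $t_1<\dots<t_{\ell+1}$, called \emph{levels}, with $t_{i+1}-t_i=\delta_i$. We identify layer $i$ with the interval $[t_i,t_{i+1})$. Whatever is defined at level $t_i$ remains in force throughout layer $i$. All intervals below are half-open and have levels as endpoints. For a hierarchy, $U(u,v)$ is the first level at which $u$ and $v$ share a cluster, or $t_{\ell+1}$ if they never do.

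\paragraph{The LP.} There is a variable $x_i(u,v)\in[0,1]$ for each layer and each pair. Each $x_i$ satisfies the triangle inequality, and $x_{i+1}\le x_i$. The cost of a pair is
\[
e(u,v)=\sum_{i:\,uv\in E_i^+}\delta_i\,x_i(u,v)+\sum_{i:\,uv\notin E_i^+}\delta_i\,(1-x_i(u,v)).
\]
Every hierarchy gives a feasible $0/1$ solution with $e=\err$. Fix any feasible solution.

\begin{definition}
Let $h(u,v)$ be the first level $t_i$ with $x_i(u,v)\le1/14$, or $t_{\ell+1}$ if there is none. Let $G_t$ be the graph of pairs with $h(u,v)\le t$. Let $d_t$ be its shortest-path distance and $N_t[u]$ the closed neighborhood of $u$ in it. At time $t$, a vertex $v$ is \emph{near} $u$ if $d_t(u,v)\le1$, \emph{gray} for $u$ if $2\le d_t(u,v)\le13$, and \emph{far} from $u$ otherwise.
\end{definition}

We use throughout that $d_t$ never increases with $t$. In particular, a pair is first far, then gray and then near, and it may skip stages. Let $g(u,v)$ be the first level at which the pair is not far. Its total gray time is $s(u,v)=h(u,v)-g(u,v)$.

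\begin{lemma}\label{lem:lp}
For every pair, $s(u,v)\le14\,e(u,v)$. Every hierarchy satisfies $\err(u,v)\le14\,e(u,v)+|U(u,v)-h(u,v)|$.
\end{lemma}
\begin{proof}
A pair that is gray in layer $i$ has $1/14<x_i(u,v)\le13/14$, by the triangle inequality. Whatever its label, the LP pays at least $\delta_i/14$ for it in that layer. This gives the first claim. Now let $uv$ be a disagreement in a layer $i$ that does not lie between $U(u,v)$ and $h(u,v)$. Then either it is positive with $x_i(u,v)>1/14$, or it is negative with $x_i(u,v)\le1/14$. Again the LP pays at least $\delta_i/14$.
\end{proof}

\begin{definition}
For a set $I$ of times, $\near(u,I)\in\mathbb R^V$ is the vector whose $v$-th entry is the amount of time in $I$ during which $v$ is near $u$. The vector $\gray(u,I)$ is defined in the same way.
\end{definition}

Always $\norm{\gray(u,I)}\le\norm{s_u}$. If $I$ is the disjoint union of sets $I_j$, then
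\begin{equation}\label{eq:super}
\sum_j\norm{\gray(u,I_j)}^p\le\norm{\gray(u,I)}^p .
\end{equation}
The next lemma adds up intervals in which the near time is paid for by the gray time. For $K\ge1$, put $\Lambda(K)=K$ if $p=1$, and $\Lambda(K)=p(4K)^p$ if $p>1$.

\begin{lemma}\label{lem:sum}
Let $J_1,\dots,J_m$ be disjoint intervals with union $J$, and let $K\ge1$. Suppose that $\norm{\near(u,J_j)}\le K\norm{\gray(u,J_j)}$ for every $j$. Then $\norm{\near(u,J)}\le\Lambda(K)\norm{\gray(u,J)}$. The same holds if all vectors are restricted to a fixed set of coordinates.
\end{lemma}
\begin{proof}
For $p=1$, add the inequalities. Let $p>1$, and number the intervals in order of time. Put $z=\near(u,J)$, $y=\gray(u,J)$ and $y_j=\gray(u,J_j)$. Let $r_j=|J_j|+\dots+|J_m|$, and let $n_j$ be the number of coordinates $v$ that are near $u$ at the start of $J_j$.

Write $z=z'+z''$, where $z''(v)$ is the total length of the intervals at whose start $v$ is already near $u$. The entry $z'(v)$ comes from at most one interval. So $\norm{z'}^p\le\sum_j\norm{\near(u,J_j)}^p\le K^p\norm y^p$, by~\eqref{eq:super}. For $z''$, telescoping gives
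\[
\norm{z''}^p=\sum_j n_j\,(r_j^p-r_{j+1}^p)\le p\sum_j n_j|J_j|\,r_j^{p-1}.
\]
The hypothesis implies $n_j|J_j|^p\le K^p\sum_v y_j(v)^p$. If $y_j(v)>0$, then $v$ is gray or near throughout all later intervals, and hence
\[
y_j(v)\,r_j/|J_j|\le y_j(v)+r_{j+1}\le y(v)+z(v).
\]
Therefore $n_j|J_j|\,r_j^{p-1}\le K^p\sum_v y_j(v)\,(y(v)+z(v))^{p-1}$. Summing over $j$ and applying H\"older's inequality,
\[
\norm{z''}^p\le pK^p\norm y\,(\norm y+\norm z)^{p-1}.
\]
If $\norm z\le2K\norm y$, we are done. Otherwise $\norm{z''}\ge\norm z/2$ and $\norm y+\norm z\le2\norm z$, and the last inequality gives $\norm z\le p(4K)^p\norm y$.
\end{proof}

\section{Algorithm}

\begin{definition}
A vertex $u$ is \emph{clean} at a level $t\le t_\ell$ if
\begin{equation}\label{eq:clean}
\norm{\gray(u,[t,t'))}\le\tfrac18\norm{\near(u,[t,t'))}\qquad\text{for every level }t'>t.
\end{equation}
\end{definition}

\paragraph{Algorithm Description.} Algorithm~\ref{alg} maintains a partition in which each cluster has a leader. The leader need not belong to the cluster. At each level we choose a maximal well-separated set of clean vertices as pivots. Each pivot merges the clusters whose leaders are close to it, and becomes the leader of the result. We regard the result as a newly \emph{formed} cluster, even if only one cluster took part. The initial singletons count as formed at level $t_1$. Lemma~\ref{lem:pivots} shows that no two pivots claim the same cluster.

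\begin{algorithm}[ht]
\caption{\textsc{LookAhead}$(h)$}\label{alg}
\begin{algorithmic}[1]
\State Every vertex $v$ forms a cluster $\{v\}$ with leader $v$.
\For{$i$ from $1$ to $\ell$}
\State $t\gets t_i$
\State Let $P$ be a maximal set of vertices that are clean at $t$ and have pairwise distance $d_t\ge3$.
\For{all pivots $c\in P$ simultaneously}
\State Merge all clusters whose leader $c'$ has $d_t(c,c')\le6$, and make $c$ the new leader.
\EndFor
\State Let $\mathcal C_i$ be the current partition.
\EndFor
\State \Return $\mathcal C_1,\dots,\mathcal C_\ell$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:alg}
The output of Algorithm~\ref{alg} satisfies $\norm{U_u-h_u}\le\gamma_p\norm{s_u}$ for every vertex $u$, where $\gamma_1=14.4$ and $\gamma_p=2^{O(p)}$.
\end{theorem}
\begin{proof}
The four subsections below establish the following.
\begin{enumerate}
\item (Majority.) More than half of every cluster is near its leader.
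\item (Bounded Drift.) The gray time of $u$ pays for the drift of its leaders.
\item (Late Merges.) $\norm{(U_u-h_u)_+}\le\big(\Lambda(8)+2\Lambda(1)\big)\norm{s_u}$.
\item (Early Merges.) $\norm{(h_u-U_u)_+}\le\big(\frac{17}5+\frac1{2^{1/p}-1}\big)\norm{s_u}$.
\end{enumerate}
The first two items are used to prove the last two. Adding the last two gives the theorem. For $p=1$ the constant is $10+4.4$.
\end{proof}

Theorem~\ref{thm:round} follows at once. By Lemma~\ref{lem:lp},
\[
\rho_p(u)\le14\norm{e_u}+\gamma_p\norm{s_u}\le14(1+\gamma_p)\norm{e_u},
\]
and $14\cdot15.4<216$.

\begin{remark}
Testing~\eqref{eq:clean} for all $u$, $t$ and $t'$ takes polynomial time. If $p$ is not an integer, a numerical test suffices. We need only that accepted vertices satisfy~\eqref{eq:clean}, and that rejected vertices violate it with $1/16$ in place of $1/8$. This replaces $\Lambda(8)$ by $\Lambda(16)$.
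\end{remark}

\subsection{Majority}

If $u$ is clean at $t$, then taking $t'$ to be the next level in~\eqref{eq:clean} shows that
\begin{equation}\label{eq:instant}
\text{at most }|N_t[u]|/8\text{ vertices are gray for }u\text{ at time }t.
\end{equation}

\begin{lemma}\label{lem:pivots}
Distinct pivots of a level $t$ are at distance at least $13$. If $u$ is clean at $t$, then after the merges of level $t$ at most one cluster has its leader within distance $4$ of $u$.
\end{lemma}
\begin{proof}
Suppose that two clean vertices are at a distance between $3$ and $12$. Then the neighborhood of each is gray for the other. By~\eqref{eq:instant}, each neighborhood is at most $1/8$ as large as the other, which is impossible.

For the second claim, maximality gives a pivot $c$ with $d_t(u,c)\le2$. A leader within distance $4$ of $u$ is within distance $6$ of $c$. It is not another pivot, by the first claim. It is not the leader of an older cluster, since $c$ would have absorbed that cluster. So it leads the cluster just formed by $c$.
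\end{proof}

\begin{lemma}\label{lem:majority}
Let $Q$ be a cluster formed at level $a$ with leader $c$. Then more than half of $Q$ lies in $N_a[c]$. Moreover, for every vertex $z$ and every time $t\ge a$:
\begin{enumerate}
\item[(a)] If $d_t(z,c)\ge3$, then $Q$ has at most as many vertices near $z$ as vertices gray for $z$.
\item[(b)] If $d_t(z,c)\le12$, then $Q$ has at most as many vertices far from $z$ as vertices gray for $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the order of formation. All claims are immediate for the initial singletons.

Let $Q$ be formed by the pivot $c$. At time $a$, at most $k=|N_a[c]|/8$ vertices are gray for $c$. The absorbed clusters have their leaders within distance $6$ of $c$. By (b) for these clusters, $|Q\setminus N_a[c]|\le2k$. The other clusters that existed before the merges have their leaders at distance at least $7$. By (a) for those clusters, they contain at most $k$ vertices of $N_a[c]$. Hence $|Q\cap N_a[c]|\ge7k>2k$, which is the first claim.

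Each $v\in Q$ has passed through a chain of clusters $\{v\}=Q_0\subseteq Q_1\subseteq\dots\subseteq Q$. The first leader in the chain is $v$, and consecutive leaders are within distance $6$ at time $t$.

For (a), let $v$ be near $z$. Take the first cluster in its chain whose leader is at distance at least $3$ from $z$. That distance is at most $8$, so the neighborhood of this leader is gray for $z$. Thus more than half of this cluster is gray for $z$. The clusters obtained from different $v$ are nested or disjoint. The maximal ones are disjoint subsets of $Q$, they contain all the near vertices of $Q$, and each has a gray majority. This proves (a).

For (b), let $v$ be far from $z$. Take the first cluster in its chain whose leader is within distance $12$ of $z$. That distance is at least $7$, so again the neighborhood of the leader is gray for $z$. We conclude in the same way.
\end{proof}

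\subsection{Bounded Drift}

For the rest of this section, fix a vertex $u$. Put $c_0=u$ and $a_0=t_1$. Let $c_1,\dots,c_m$ be the pivots that successively absorb the cluster of $u$, at the levels $a_1<\dots<a_m$. For $j\ge1$, the vertex $c_j$ is clean at $a_j$ and $d_{a_j}(c_{j-1},c_j)\le6$. We say that $c_j$ is \emph{born} at time $a_j$.

\begin{definition}
For an index $i$ and a level $T>a_i$, define $\out_i(T)\in\mathbb R^V$ as follows. Its $v$-th entry is the amount of time in $[a_i,T)$ during which $v$ is not near $c_i$, but is near some $c_j$ with $j>i$ that has already been born.
\end{definition}

So $\out_i(T)$ records how much the later leaders bring in from outside the neighborhood of $c_i$. Some of these vertices are far from $c_i$, and the LP may pay nothing for them. The next lemma shows that they add little to the gray time.

\begin{lemma}\label{lem:drift}
For every $i\ge0$ and every level $T>a_i$, we have $\norm{\out_i(T)}\le\frac65\norm{\gray(c_i,[a_i,T))}$.
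\end{lemma}
\begin{proof}
We use downward induction on $i$. For $i=m$ the left side is zero. Let $i<m$. Every $c_j$ with $j>i$ is clean at $a_j$, and $\frac65\cdot\frac18<\frac16$. So the induction hypothesis gives
\begin{equation}\label{eq:ih}
\norm{\out_j(T')}\le\tfrac16\norm{\near(c_j,[a_j,T'))}\qquad\text{for all }j>i\text{ and all levels }T'>a_j.
\end{equation}

\emph{Periods.} Call a time $t\in[a_i,T)$ \emph{exposed} if some $c_j$ with $j>i$ has been born and has $d_t(c_i,c_j)\ge5$. We cover the exposed times by disjoint \emph{periods} $I_q=[\sigma_q,\tau_q)$, for $q=1,2,\dots$, defined as follows.
\begin{itemize}
\item $\sigma_q$ is the first exposed time that is not in an earlier period.
\item $j_q$ is the smallest index $j>i$ with $d_{\sigma_q}(c_i,c_j)\ge5$. We write $b_q=c_{j_q}$.
\item $\tau_q$ is the first time at which $b_q$ is within distance $2$ of $c_i$, or $T$ if that is earlier.
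\end{itemize}
Leaders are born in order, so $b_q$ is born by time $\sigma_q$. Its predecessor $c_{j_q-1}$ is then within distance $4$ of $c_i$. Hence
\begin{equation}\label{eq:period}
3\le d_t(c_i,b_q)\le10\qquad\text{for }t\in I_q .
\end{equation}
Since distances never increase, $j_1<j_2<\cdots$. Put
\[
A_q=\norm{\near(b_q,[a_{j_q},\tau_q))},\qquad \Gamma_q=\norm{\gray(c_i,I_q)} .
\]

\emph{A recursion.} We claim that
\begin{equation}\label{eq:rec}
A_q\le\Gamma_q+\tfrac16A_{q-1}\ \text{ if }q>1\text{ and }\sigma_q=\tau_{q-1},\qquad\quad A_q\le\Gamma_q\ \text{ otherwise.}
\end{equation}
Split the interval $[a_{j_q},\tau_q)$ at $\sigma_q$. During $I_q$, every vertex near $b_q$ is gray for $c_i$, by~\eqref{eq:period}. So this part contributes at most $\Gamma_q$.

Suppose that the part $[a_{j_q},\sigma_q)$ is nonempty. All of its times are exposed, because $b_q$ has been born and is at distance at least $5$ from $c_i$. They therefore lie in earlier periods, which forces $q>1$ and $\sigma_q=\tau_{q-1}$. At time $\sigma_q$, the vertex $b_{q-1}$ is within distance $2$ of $c_i$, while $b_q$ is at distance at least $5$. So $b_{q-1}$ and $b_q$ are at distance at least $3$ from each other, at that time and at all earlier times. A vertex that is near $b_q$ at a time in $[a_{j_q},\sigma_q)$ is thus not near $b_{q-1}$, and this time is counted in $\out_{j_{q-1}}(\tau_{q-1})$. By~\eqref{eq:ih}, this part contributes at most $A_{q-1}/6$. This proves~\eqref{eq:rec}.

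Applying Minkowski's inequality to~\eqref{eq:rec}, and then~\eqref{eq:super}, we obtain
\begin{equation}\label{eq:sumA}
\Big(\sum_qA_q^p\Big)^{1/p}\le\frac65\Big(\sum_q\Gamma_q^p\Big)^{1/p}\le\frac65\norm{\gray(c_i,[a_i,T))}.
\end{equation}

\emph{The far vertices.} Let $f(v)$ be the part of the $v$-th entry of $\out_i(T)$ during which $v$ is far from $c_i$. Entrywise, $\out_i(T)\le\gray(c_i,[a_i,T))+f$.

Suppose that $f(v)>0$. The times counted in $f(v)$ form an interval $[\alpha,\omega)$. From time $\alpha$ on, $v$ is near some $c_j$ with $j>i$ and $a_j\le\alpha$. Let $t$ be a time in the last layer of $[\alpha,\omega)$. Then $d_t(c_i,c_j)\ge13$. So $t$ is exposed and lies in some period $I_q$, and hence $\omega\le\tau_q$. At time $t$, the leaders $c_{i+1},\dots,c_{j_q}$ are all within distance $10$ of $c_i$, so $j>j_q$. Also $d_t(b_q,v)\ge14-10$, so $v$ is not near $b_q$ at any time before $\omega$. It follows that all of $[\alpha,\omega)$ is counted in the $v$-th entry of $\out_{j_q}(\tau_q)$.

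Each $v$ is thereby charged to a single period. By~\eqref{eq:ih} and~\eqref{eq:sumA},
\[
\norm f\le\Big(\sum_q\norm{\out_{j_q}(\tau_q)}^p\Big)^{1/p}\le\frac16\Big(\sum_qA_q^p\Big)^{1/p}\le\frac15\norm{\gray(c_i,[a_i,T))} .\qedhere
\]
\end{proof}

Drift can also keep $u$ away from its own neighbors. We say that $u$ is \emph{astray} at time $t$ if the leader of its current cluster is at distance at least $5$ from $u$.

\begin{lemma}\label{lem:astray}
The times at which $u$ is astray are covered by disjoint intervals $J$, each of which satisfies $\norm{\near(u,J)}\le\norm{\gray(u,J)}$.
\end{lemma}
\begin{proof}
Take the periods from the previous proof, for $i=0$ and $T=t_{\ell+1}$. Every time at which $u$ is astray is exposed, so the periods cover these times. By~\eqref{eq:period}, every vertex near $u$ during $I_q$ is gray for $b_q$. Since $b_q$ is clean at $a_{j_q}$,
\[
\norm{\near(u,I_q)}\le\norm{\gray(b_q,[a_{j_q},\tau_q))}\le A_q/8 .
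\]
Call $q$ \emph{fresh} if $A_q\le2\Gamma_q$. By~\eqref{eq:rec}, $q=1$ is fresh, and every $q$ that is not fresh has $\sigma_q=\tau_{q-1}$ and $A_q\le A_{q-1}/3$. So a fresh period $I_r$, together with the non-fresh periods that directly follow it, forms an interval $J$. For this interval,
\[
\norm{\near(u,J)}\le\tfrac18A_r\big(1+\tfrac13+\tfrac19+\cdots\big)\le\tfrac38\Gamma_r\le\norm{\gray(u,J)} .\qedhere
\]
\end{proof}

\subsection{Late Merges}

\begin{lemma}\label{lem:late}
$\norm{(U_u-h_u)_+}\le\big(\Lambda(8)+2\Lambda(1)\big)\norm{s_u}$.
\end{lemma}
\begin{proof}
The entry $(U(u,v)-h(u,v))_+$ is the amount of time during which $v$ is near $u$ but in another cluster. We bound the contributions of three kinds of times, which together cover $[t_1,t_{\ell+1})$.

\emph{Times at which $u$ is not clean.} Take the first such level $t$ and a level $t'$ for which~\eqref{eq:clean} fails. Record the interval $[t,t')$, and repeat from $t'$. This covers these times by disjoint intervals $J$ with $\norm{\near(u,J)}\le8\norm{\gray(u,J)}$. By Lemma~\ref{lem:sum}, they contribute at most $\Lambda(8)\norm{s_u}$.

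\emph{Times at which $u$ is astray.} By Lemmas~\ref{lem:astray} and~\ref{lem:sum}, they contribute at most $\Lambda(1)\norm{s_u}$.

\emph{Times at which $u$ is clean and not astray.} For a level $T$, let $X_T=\{v\ne u:U(u,v)=T\}$. Consider a layer of this kind that lies before $T$. In this layer, $X_T$ is a union of clusters other than that of $u$. The leader of the cluster of $u$ is within distance $4$ of $u$, so by Lemma~\ref{lem:pivots} all other leaders are at distance at least $5$. By Lemma~\ref{lem:majority}(a), $X_T$ has at most as many vertices near $u$ as vertices gray for $u$. We can therefore apply Lemma~\ref{lem:sum} to these layers, with $K=1$ and the coordinates $X_T$. The sets $X_T$ are disjoint, so summing $p$-th powers over $T$ bounds the contribution by $\Lambda(1)\norm{s_u}$.
\end{proof}

\subsection{Early Merges}

\begin{lemma}\label{lem:early}
$\norm{(h_u-U_u)_+}\le\big(\frac{17}5+\frac1{2^{1/p}-1}\big)\norm{s_u}$.
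\end{lemma}
\begin{proof}
Let $Q_0=\{u\}$, let $Q_j$ be the cluster of $u$ formed at level $a_j$, and put $X_j=Q_j\setminus Q_{j-1}$. Vertices outside $Q_m$ have $U(u,v)=t_{\ell+1}$ and contribute nothing. Let $w_j$ be the first level $t\ge a_j$ with $d_t(u,c_j)\le6$. It exists because $G_{t_{\ell+1}}$ is complete. For $v\in X_j$ we have $U(u,v)=a_j$, and so
\[
(h(u,v)-U(u,v))_+\le s(u,v)+y(v)+z(v),\quad\text{where }\ y(v)=w_j-a_j,\ \ z(v)=(g(u,v)-w_j)_+ .
\]

We first bound $y$. Fix $\lambda\ge0$ such that some $y(v)$ exceeds $\lambda$, and let $j\ge1$ be the largest index with $w_j-a_j>\lambda$. All $v$ with $y(v)>\lambda$ lie in $Q_j$, and $|Q_j|\le2|N_{a_j}[c_j]|$ by Lemma~\ref{lem:majority}. Throughout $[a_j,w_j)$, each vertex of $N_{a_j}[c_j]$ is near $c_j$ and not near $u$. So its entry in $\out_0(t_{\ell+1})$ exceeds $\lambda$. Thus, for every $\lambda$, the vector $y$ has at most twice as many entries above $\lambda$ as $\out_0(t_{\ell+1})$ has. Integrating against $p\lambda^{p-1}d\lambda$ and using Lemma~\ref{lem:drift},
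\[
\norm y\le2^{1/p}\norm{\out_0(t_{\ell+1})}\le\tfrac{12}5\norm{s_u}.
\]

Now we bound $z$. The set $X_j$ is a union of earlier clusters whose leaders are within distance $6$ of $c_j$ at time $a_j$. At any time $t\ge w_j$, these leaders are within distance $12$ of $u$. By Lemma~\ref{lem:majority}(b),
\[
|\{v\in X_j:g(u,v)>t\}|\le\tfrac12\,|\{v\in X_j:h(u,v)>t\}| .
\]
Integrate against $p(t-w_j)^{p-1}dt$ and sum over $j$. Since $(h(u,v)-w_j)_+\le z(v)+s(u,v)$, we get $\norm z\le2^{-1/p}(\norm z+\norm{s_u})$. Hence $\norm z\le\norm{s_u}/(2^{1/p}-1)$. Adding the bounds for $s_u$, $y$ and $z$ proves the lemma.
\end{proof}

\section{Algorithms for Hierarchies and Ultrametrics}

\begin{proof}[Proof of Item 1 of Theorem~\ref{thm:main}]
Minimize $F\big((\norm{e_u})_u\big)$ over the feasible region of the LP. This is a convex program, because $e$ is a nonnegative affine function of $x$ and $F$ is a monotone norm. Its value is at most $\OPT$. We round the solution by Theorem~\ref{thm:round}, and the monotonicity of $F$ bounds the objective by $C_p$ times the value of the solution.

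For the min-max objective the program is an LP, and we solve it exactly. In general, we first test directly whether $\OPT=0$. If not, some vertex pays at least $\min_i\delta_i$ in every hierarchy. The ellipsoid method~\cite{GLS88} then finds a solution of value at most $2\,\OPT$ in polynomial time.
\end{proof}

For the next item we allow $D$ and $U$ to take any real values, which we will need for trees. We require only that $U(u,v)\le\max(U(u,w),U(w,v))$ for distinct $u,v,w$. The output uses only values of $D$, so it is an ordinary ultrametric when $D$ is positive.

\begin{proof}[Proof of Item 2 of Theorem~\ref{thm:main}]
If $D$ is itself an ultrametric, return it. Otherwise take the distinct values of $D$ as the levels $t_1<\dots<t_{\ell+1}$, and let $E_i^+=\{uv:D(u,v)\le t_i\}$. For any hierarchy, the function $U$ is an ultrametric and $\err(u,v)=|U(u,v)-D(u,v)|$.

Conversely, let $U^*$ be any ultrametric. Let $x_i(u,v)$ be the fraction of the interval $[t_i,t_{i+1})$ that lies below $U^*(u,v)$. This is a feasible LP solution, and $e(u,v)\le|U^*(u,v)-D(u,v)|$. So the convex program above has value at most $\OPT$. Since $D$ is not an ultrametric, every $U^*$ errs by at least $\min_i\delta_i/2$ on some pair. We can therefore solve the program and round as before.
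\end{proof}

\section{Algorithm for Tree Metrics}

A tree metric on $V$ is given by a tree with nonnegative edge lengths whose nodes include $V$. As in~\cite{ABFPT99}, we root the tree and subtract the depths of the vertices, which leaves an ultrametric. That reduction uses $D(a,u)$ as the depth of $u$, for some root $a\in V$. This is not enough for a local objective, because one bad entry $D(a,u)$ would be copied into the whole row of $u$. We instead root the tree near its center and estimate each depth from many entries.

Let $T^*$ be an optimal tree, and write $T^*(\cdot,\cdot)$ for its distances. Put $\xi(u,v)=|T^*(u,v)-D(u,v)|$, with $D(u,u)=0$. Let $\beta_u=\norm{\xi_u}$, and let $\bar\beta$ be the average of the $\beta_u$.

\begin{lemma}\label{lem:depth}
From $D$ one can compute $n^3$ vectors $r\in\mathbb R^V$, one of which has the following property. There are a node $c$ of $T^*$ and a number $\mu$ such that the errors $\Delta_u=|r_u-T^*(u,c)-\mu|$ satisfy
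\[
\norm{(\Delta_u+\Delta_v)_{v\in V}}\le10\beta_u+170\bar\beta\qquad\text{for every }u.
\]
\end{lemma}
\begin{proof}
For every triple $(a,b,z_0)\in V^3$, define
\[
r'_z=\max\big(D(a,z)-D(a,z_0),\ D(b,z)-D(b,z_0)\big),
\]
and let $r_u$ be the $\lceil n/4\rceil$-th largest of the numbers $D(u,z)-r'_z$ for $z\in V$. We show that some triple works.

\emph{Choice of the triple.} Let $c_0$ be a node such that each component of $T^*-c_0$ contains at most $n/2$ vertices of $V$. More than $n/2$ vertices $a$ have $\beta_a\le2\bar\beta$. So there are two such vertices $a,b$, possibly equal, whose connecting path contains $c_0$.

Put $\theta=2\bar\beta(20/n)^{1/p}$, and call $z$ \emph{accurate} if $\xi(a,z)\le\theta$ and $\xi(b,z)\le\theta$. At most $n/10$ vertices are not accurate. Project all vertices onto the path from $a$ to $b$. Choose an accurate $z_0$ whose projection $c$ is a median of the projections of the accurate vertices, and let $\mu=T^*(c,z_0)$.

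A component of $T^*-c$ that meets the path contains at most half of the accurate vertices, and hence at most $0.55n$ vertices of $V$. Any other component avoids $c_0$, and so contains at most $n/2$ vertices of $V$.

\emph{Accuracy of $r$.} For every $z$, the node $c$ lies on the path from $z$ to $a$ or on the path from $z$ to $b$. Hence the formula for $r'_z$, evaluated with $T^*$ in place of $D$, equals $T^*(c,z)-\mu$. For accurate $z$, the value $r'_z$ is within $2\theta$ of this.

Let $\eta_u\ge0$ be the least number such that $\xi(u,z)>\eta_u$ for at most $n/10$ vertices $z$. For all but $n/5$ choices of $z$, the number $D(u,z)-r'_z$ is within $\eta_u+2\theta$ of $T^*(u,z)-T^*(c,z)+\mu$. The latter is at most $T^*(u,c)+\mu$. Equality holds whenever $c$ lies on the path from $u$ to $z$, which is the case for at least $0.45n$ vertices $z$. Since $n/5<n/4$ and $0.45n-n/5=n/4$, we conclude that $\Delta_u\le\eta_u+2\theta$.

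\emph{Size of $\eta$.} At least $n/10$ vertices $z$ have $\xi(u,z)\ge\eta_u$. This gives $n^{1/p}\eta_u\le10\beta_u$. Next, let $S_z$ be the sum of $\eta_u^p$ over those $u$ with $\xi(u,z)\ge\eta_u$. Then $S_z\le\beta_z^p$ and $S_z\le\norm\eta^p$, so $S_z\le\beta_z\norm\eta^{p-1}$. The average of the $S_z$ is at least $\norm\eta^p/10$. Hence $\norm\eta\le10\bar\beta$.

Finally $2\theta n^{1/p}\le80\bar\beta$. Therefore $n^{1/p}\Delta_u+\norm\Delta\le(10\beta_u+80\bar\beta)+90\bar\beta$.
\end{proof}

\begin{proof}[Proof of Item 3 of Theorem~\ref{thm:main}]
For each vector $r$ from Lemma~\ref{lem:depth}, use Item 2 to fit an ultrametric $U$ to $D'(u,v)=D(u,v)-r_u-r_v$. Put
\[
U'(u,v)=\max\big(U(u,v),-2r_u,-2r_v\big),\qquad T(u,v)=U'(u,v)+r_u+r_v .
\]
Then $U'$ is an ultrametric. In its dendrogram, place each internal node with value $y$ at depth $-y/2$, and each leaf $u$ at depth $r_u$. All edge lengths are nonnegative, and the distance between $u$ and $v$ is $T(u,v)$. So $T$ is a tree metric. We return the best of these trees.

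Consider the vector $r$ promised by Lemma~\ref{lem:depth}, and put $W(u,v)=\xi(u,v)+\Delta_u+\Delta_v$. Then $\norm{W_u}\le11\beta_u+170\bar\beta$. Since $F$ is a symmetric norm, $F(\bar\beta,\dots,\bar\beta)\le F(\beta)=\OPT$. Hence $F\big((\norm{W_u})_u\big)\le181\,\OPT$.

Let $r^*_u=T^*(u,c)+\mu$ and $U^*(u,v)=T^*(u,v)-r^*_u-r^*_v$. If we root $T^*$ at $c$, then $U^*(u,v)$ equals $-2\mu$ minus twice the depth of the lowest common ancestor of $u$ and $v$. So $U^*$ is an ultrametric, and $|U^*-D'|\le W$. If $\alpha$ is the ratio of Item 2, then $U$ fits $D'$ with objective value at most $181\alpha\,\OPT$.

The triangle inequality in $T^*$ gives $U^*(u,v)\ge-2\min(r^*_u,r^*_v)$. Consequently,
\[
-2\min(r_u,r_v)\le U^*(u,v)+2(\Delta_u+\Delta_v)\le D'(u,v)+3W(u,v).
\]
It follows that $|T-D|=|U'-D'|\le|U-D'|+3W$ on every pair. So $T$ has objective value at most $181(\alpha+3)\,\OPT$.
\end{proof}

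\end{document}
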